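# Sofic models for quantum spin systems and the entropy of noncommutative Bernoulli shifts

Claude

*Autonomous unpublished manuscript*

**Abstract.** Vaes and Verraedt asked whether the base entropy is a conjugacy invariant for noncommutative Bernoulli actions of nonamenable groups. We prove that it is for free groups, and more generally for all groups with a co-amenable approximately treeable subgroup. For these groups the entropy is even monotone under equivariant embeddings, which is false for classical Bernoulli shifts. The proof is a dimension count on sofic approximations. Its main input is that every invariant state of a quantum spin system over such a group has finite models.

## 1. Introduction

Let $\Gamma$ be a countably infinite group. Let $P\ne\mathbb C$ be a type I factor with separable predual, and let $\phi$ be a faithful normal state on $P$ whose density has eigenvalues $p_i$. Put
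$$H(\phi)=-\sum_i p_i\log p_i\in(0,\infty].$$
The shift action of $\Gamma$ on the infinite tensor product $(P,\phi)^\Gamma$ is the *noncommutative Bernoulli shift*. The centralizer $R_\phi$ of the product state is the hyperfinite $\mathrm{II}_1$ factor, and the restriction of the action to $R_\phi$ is the *Connes–Størmer shift*. When $\phi$ is the trace of $M_n$, the two actions coincide, and we call them the *$n$-shift*.

### Previous results

For $\Gamma=\mathbb Z$, the entropy $H(\phi)$ is a conjugacy invariant by Connes–Størmer [CS] and Connes–Narnhofer–Thirring [CNT]. These arguments depend on amenability. Nicoara and Popa [NP] recently proved that entropy is a complete invariant for Connes–Størmer shifts of $\mathbb Z$ with finite-dimensional bases.

For certain nonamenable groups, Popa [P1, P2] showed that the group generated by the ratios $p_i/p_j$ is an invariant; see also [VV]. This group is trivial for every $n$-shift.

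For commutative bases, Bowen proved that entropy is an invariant over free groups [B2] and over sofic groups [B3]. Vaes and Verraedt [VV, Introduction] call it highly plausible that $H(\phi)$ is an invariant for large classes of groups, and pose this as an open problem for, "say, sofic groups". To our knowledge it was not known for any nonamenable group. In particular, it was not known whether the $2$-shift and the $3$-shift of $\mathbb F_2$ are conjugate.

### New results

A group $\Gamma$ is *approximately treeable* (see [GST]) if the following holds. For every finite $N\subset\Gamma$ and $\varepsilon>0$, there is a $\Gamma$-invariant random forest with vertex set $\Gamma$ in which $N$ lies in the component of $e$ with probability greater than $1-\varepsilon$. A subgroup $\Lambda\le\Gamma$ is *co-amenable* if the action of $\Gamma$ on $\Lambda\backslash\Gamma$ has Følner sets.

Let $\mathcal T$ be the class of countably infinite groups with a co-amenable approximately treeable subgroup. It contains:

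- all infinite treeable groups, such as free groups, surface groups and free products of amenable groups (see [CGMT]);
- all infinite free-by-amenable groups;
- all closed hyperbolic $3$-manifold groups, by virtual fibering [A].

**Theorem A.** *Let $\Gamma\in\mathcal T$, and let $(P,\phi)$ and $(Q,\psi)$ be as above. Suppose that $\theta:R_\phi\to(Q,\psi)^\Gamma$ is an equivariant, state-preserving, normal unital embedding, and that there is a state-preserving conditional expectation onto its range. Then $H(\phi)\le H(\psi)$.*

The expectation cannot be omitted, because a nearly pure state on $M_2\otimes M_2$ can restrict to the trace of $M_2$.

**Corollary.** *Let $\Gamma\in\mathcal T$.*

1. *If the shifts on $(P,\phi)^\Gamma$ and $(Q,\psi)^\Gamma$ are conjugate by a state-preserving isomorphism, then $H(\phi)=H(\psi)$.*
2. *If $R_\phi$ embeds unitally and equivariantly in $R_\psi$, then $H(\phi)\le H(\psi)$. In particular, conjugate Connes–Størmer shifts have the same entropy.*
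3. *The $n$-shifts are pairwise non-conjugate. If $\Gamma$ has an element of infinite order, then the $n$-shift embeds unitally and equivariantly in the $m$-shift if and only if $n\le m$.*

By contrast, the Ornstein–Weiss map [OW] embeds $L^\infty(4^{\mathbb F_2})$ equivariantly in $L^\infty(2^{\mathbb F_2})$.

Theorem A rests on the following result. Sofic states are defined in Section 2.

**Theorem B.** *Let $\Gamma\in\mathcal T$ and let $D$ be a finite-dimensional C\*-algebra. Every $\Gamma$-invariant state on $\bigotimes_\Gamma D$ is sofic.*

For commutative $D$ and free or treeable groups, this is due to Bowen [B1] and Elek–Lippner [ElL].

We do not settle the problem for all sofic groups. For example, we do not treat $\mathbb F_2\times\mathbb F_2$ or $SL_3(\mathbb Z)$.

### Method

Hayes [H] proved that $\ell^p(\Gamma,V)$ remembers $\dim V$. His idea was to move Voiculescu's dimension count [V] from Følner sets to the finite sets of a sofic approximation, where there is no boundary term. We use the same idea with tensor products in place of direct sums, and entropy in place of dimension.

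In the linear setting, finite models are obtained by copying finitely many coefficients onto the finite set. Overlapping quantum marginals cannot be copied in this way, so we construct the sofic approximation and the state together. We show that an edge of a tree can be cut and reglued at arbitrarily small energy cost. A variational argument then reglues infinite trees into finite graphs.

Changing a graph a few edges at a time is inspired by the interpolation method for sparse graphs [BGT]. The use of entropies of a Choi state is familiar from the index theory of quantum cellular automata [RWW].

## 2. Finite models and the dimension count

For a set $K$, write $D_K=\bigotimes_K D$. Let $N\subset\Gamma$ be finite, with $e\in N$. An *$N$-model* consists of:

- a nonempty finite set $V$ and a subset $V^\circ$;
- a map $V^\circ\times N\to V$, $(v,g)\mapsto vg$, which is injective in each variable, satisfies $ve=v$, and satisfies $(vg)g'=v(gg')$ whenever both sides are defined;
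- a state $\rho$ on $D_V$.

For $v\in V^\circ$, regard the restriction $\rho_{vN}$ as a state on $D_N$. The *statistic* of the model is
$$\frac1{|V|}\sum_{v\in V^\circ}\rho_{vN}.$$
This is a positive functional on $D_N$ of mass $|V^\circ|/|V|$. Let $\mathcal K_N$ be the closure of the set of statistics. It is compact. It is also convex, as one sees by taking disjoint unions of models with the product state.

An invariant state $\omega$ on $D_\Gamma$ is *sofic* if $\omega|_{D_N}\in\mathcal K_N$ for every $N$. The approximating models then satisfy $|V^\circ|/|V|\to1$, so their underlying sets form a sofic approximation of $\Gamma$.

We write $S$ for von Neumann entropy on a finite-dimensional C\*-algebra, computed with the trace that equals $1$ on minimal projections. Put $S(A|B)=S(A\otimes B)-S(B)$. We use strong subadditivity [LR] and two standard consequences: $S(A|B)$ is concave in the state, and it does not decrease when a channel is applied to $B$.

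**Proposition 1.** *Let $A,B$ be finite-dimensional C\*-algebras, and let $\omega$ be a sofic state on $(A\otimes B)_\Gamma$. For all finite $K,L\subset\Gamma$,*
$$S(A_K|B_L)_\omega+|K|\,S(B_e)_\omega\ge0 .$$

*Proof.* Take an $N$-model, where $N=K\cup L\cup\{e\}$. For $U\subset V$ put $f(U)=S(A_U|B_V)_\rho$. Order $V$ linearly. Strong subadditivity gives
$$f(U)\ge\sum_{u\in U}\big(f(V_{\le u})-f(V_{<u})\big).$$
Each point of $V$ lies in at most $|K|$ of the sets $vK$, $v\in V^\circ$. After adding $|K|\,|V\setminus V^\circ|$ singletons, each point is covered exactly $|K|$ times. Summing over this cover gives
$$|K|f(V)\le\sum_{v\in V^\circ}S(A_{vK}|B_{vL})+|K|\,|V\setminus V^\circ|\log\dim A .$$
On the other hand,
$$0\le S(A_V\otimes B_V)=f(V)+S(B_V)\le f(V)+\sum_{v\in V}S(B_v).$$
Therefore
$$\sum_{v\in V^\circ}\big(S(A_{vK}|B_{vL})+|K|S(B_v)\big)\ge-|K|\,|V\setminus V^\circ|\log\dim(A\otimes B).$$
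The summand is a concave continuous function of $\rho_{vN}$. Divide by $|V^\circ|$, apply Jensen's inequality, and let the statistic tend to the restriction of $\omega$. ∎

## 3. Theorem B implies Theorem A

Write $P=B(\mathcal H_0)$, and let $(e_i)$ be an eigenbasis for the density of $\phi$. Represent $(P,\phi)^\Gamma$ on
$$\bigotimes_\Gamma\Big(\mathcal H_0\otimes\overline{\mathcal H_0},\ \sum_i\sqrt{p_i}\,e_i\otimes\bar e_i\Big),$$
with product vector $\xi$. The copies of $\bar P=B(\overline{\mathcal H_0})$ commute with this representation.

Let $E$ be the state-preserving expectation onto $\theta(R_\phi)$. It is normal, and it is equivariant by uniqueness. So $T=\theta^{-1}E$ is normal, unital, completely positive, equivariant and state-preserving. Moreover $T\theta=\mathrm{id}$.

Let $q$ be the projection onto $e_1,\dots,e_n$. Put
$$P_n=qPq\oplus\mathbb C(1-q),\qquad A=\overline{P_n}\subset\bar P.$$
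Define $B=Q_m\subset Q$ in the same way. If a base is finite-dimensional, no truncation is needed. The formula
$$\omega(a\otimes b)=\langle a\,T(b)\xi,\xi\rangle$$
defines an invariant state on $(A\otimes B)_\Gamma$, and $S(B_e)_\omega\le H(\psi)$. Theorem B and Proposition 1 give
$$S(A_K|B_L)_\omega\ge-|K|H(\psi).\tag{1}$$

We have $(P_n)_K=\bigoplus_J(M_n)_J$, where $J\subset K$ is the set of sites in the summand $qPq$. Split $(\mathbb C^n)^{\otimes J}$ according to the *type* $t$ of a basis vector, meaning the number of occurrences of each $e_i$. Let $C\subset(P_n)_K$ be the block-diagonal algebra with blocks indexed by $(J,t)$. It commutes with the product density, so $C\subset R_\phi$.

Let $E_{m,L}$ be the state-preserving expectation onto $B_L$. The map $E_{m,L}\theta:C\to B_L$ is unital and completely positive, and it tends pointwise strongly to $\theta|_C$ as $m\to\infty$ and $L\uparrow\Gamma$. By (1), data processing and finite-dimensional continuity,
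$$S(A_K|C)_\sigma\ge-|K|H(\psi),\qquad\text{where }\ \sigma(a\otimes c)=\langle ac\,\xi,\xi\rangle .$$

The state $\sigma$ is a direct sum of pure states indexed by $(J,t)$. Writing $h_2$ for binary entropy, we get
$$S(A_K\otimes C)\le|K|\,h_2(\phi(q))+n\log(|K|+1).$$
Also $S(C)=|K|\,S(P_n)_\phi$. Hence
$$S(P_n)_\phi-h_2(\phi(q))\le H(\psi)+\frac{n\log(|K|+1)}{|K|}.$$
Let $|K|\to\infty$ and then $n\to\infty$. This gives $H(\phi)\le H(\psi)$. ∎

*Proof of the Corollary.* There is a state-preserving expectation onto the centralizer, and onto each of its von Neumann subalgebras. Unital embeddings of $\mathrm{II}_1$ factors preserve the trace. Theorem A therefore gives (1), (2) and the necessity statements in (3).

For $n<m$, choose a faithful state $\chi$ on a matrix algebra with $H(\chi)=\log(m/n)$. Over $\mathbb Z$, the $n$-shift is contained in the Connes–Størmer shift of $\mathrm{tr}_n\otimes\chi$. The latter is conjugate to the $m$-shift by [NP, Theorem 1.1]. Tensoring this embedding over the cosets of $\mathbb Z$ in $\Gamma$ gives the required embedding. ∎

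## 4. Cutting and repairing one edge

Let $\mathbb F$ be free on a finite set $\mathcal S$. Its Cayley tree has edges $(w,ws)$, and $N_k$ denotes the ball of radius $k$ about the identity. In this section $D$ is a full matrix algebra and $\mathcal A=D_{\mathbb F}$. An element is *local* if it is supported on finitely many sites.

Fix a self-adjoint $h\in D_{N_k}$ with $\|h\|\le1$, and let $h_w$ be its translate to $wN_k$. For states $\rho,\rho'$ put
$$\Delta(\rho',\rho)=\sum_{w\in\mathbb F}(\rho'-\rho)(h_w),$$
whenever only finitely many terms are nonzero.

A *local channel* is a channel acting on finitely many sites. A *local instrument* is a finite family $(\Phi_j)$ of completely positive maps acting on finitely many sites, whose sum is a channel. We let these maps act on states and write $\Phi_j\rho=p_j\rho^j$, where $p_j$ is the probability of outcome $j$ and $\rho^j$ is the conditional state.

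We use four standard results.

**(F1)** [BR, 6.2.4, 5.4.1, 5.4.2] The closure of $\delta(a)=i\sum_w[h_w,a]$, defined on local elements, generates an automorphism group $\tau$ of $\mathcal A$. The same holds if finitely many terms are removed. In a covariant representation, adding a local term to the interaction adds that term to the implementing Hamiltonian.

**(F2)** [BR, 5.3.19] A state $\rho$ is a *ground state* if $-i\rho(a^*\delta(a))\ge0$ for all local $a$. In its GNS representation $(\pi,\mathcal H,\xi)$, the group $\tau$ is then implemented by unitaries $e^{itH_\rho}\in\pi(\mathcal A)''$, with $H_\rho\ge0$ and $H_\rho\xi=0$.

**(F3)** (Borchers–Arveson [BR, 3.2.46]) Suppose that a unitary group whose generator is bounded below normalizes a von Neumann algebra $M$. Then the induced automorphism group is implemented by a positive generator affiliated with $M$.

**(F4)** [EfL, C] If $M\subset B(\mathcal H)$ is a hyperfinite factor, then multiplication extends to a \*-homomorphism $M\otimes_{\min}M'\to B(\mathcal H)$.

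**Lemma 2.** *If $\Delta(\Phi\rho,\rho)\ge0$ for every local channel $\Phi$, then $\rho$ is a ground state.*

*Proof.* For local $a$ and $b=b^*$, differentiate at time $0$ along the semigroups generated by
$$x\mapsto\pm i[b,x],\qquad x\mapsto a^*xa-\tfrac12(a^*ax+xa^*a).$$
The first gives $\rho\circ\delta=0$ on local elements, so $-i\rho(a^*\delta(a))$ is real. The second shows that its real part is nonnegative. ∎

The next lemma approximates an operation in a weak closure by a local one, while controlling the total energy change.

Let $\mathcal A$ act on a separable Hilbert space on which $\tau$ is implemented by a strongly continuous unitary group. Put $M=\mathcal A''$, and let $\zeta$ be a unit vector inducing the state $\rho$. Let $\mathbb C^{d+1}$ have basis $e_0,\dots,e_d$, and put $\tilde\zeta=\zeta\otimes e_0$. Extend $\tau$ and $\delta$ to $M\otimes M_{d+1}$, trivially on the second factor. For self-adjoint $X$ such that $t\mapsto\tau_t(X)$ is $C^1$ in norm, define
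$$c(X)=\int_0^1\langle e^{-irX}\delta(X)e^{irX}\tilde\zeta,\tilde\zeta\rangle\,dr=-i\langle e^{-iX}\delta(e^{iX})\tilde\zeta,\tilde\zeta\rangle .$$
If $X$ is local, applying $e^{iX}$ and discarding $\mathbb C^{d+1}$ is a local channel $\Phi$, and $c(X)=\Delta(\Phi\rho,\rho)$.

**Lemma 3.** *For every such $X$ and every $\varepsilon>0$, there is a local self-adjoint $X'\in\mathcal A\otimes M_{d+1}$ with*
$$|c(X')-c(X)|<\varepsilon,\qquad\|e^{iX'}\tilde\zeta-e^{iX}\tilde\zeta\|<\varepsilon.$$

*Proof.* Both $c(X)$ and $e^{iX}\tilde\zeta$ are continuous under bounded strong convergence of the pair $(X,\delta X)$. We make three successive approximations of this kind.

First replace $X$ by $X_f=\int f(t)\tau_t(X)\,dt$, where $f$ belongs to a smooth, compactly supported approximate identity. Then $X_f\to X$ and $\delta X_f\to\delta X$ in norm.

Next fix $f$. By Kaplansky's theorem, there is a bounded sequence of self-adjoint $Y_j\in\mathcal A\otimes M_{d+1}$ tending strongly to $X$. The elements $(Y_j)_f$ and $\delta((Y_j)_f)=-\int f'(t)\tau_t(Y_j)\,dt$ are bounded, and they tend strongly to $X_f$ and $\delta X_f$.

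Finally, by (F1), $(Y_j)_f$ is a limit of local self-adjoint elements in the graph norm of $\delta$. ∎

Fix $s\in\mathcal S$. Removing the edge $(1,s)$ splits the tree into halves $L\ni1$ and $R\ni s$. For a state $\rho$, put
$$\rho^{\mathrm{cut}}=\rho|_{D_L}\otimes\rho|_{D_R}.$$
Let $W$ be the finite sum of those $h_w$ for which $wN_k$ meets both halves. Then $\Delta(\rho^{\mathrm{cut}},\rho)=\rho^{\mathrm{cut}}(W)-\rho(W)$.

**Lemma 4.** *If $\rho$ is a factorial ground state and $\varepsilon>0$, there is a local channel $\Psi$ with $\Delta(\Psi\rho^{\mathrm{cut}},\rho)<\varepsilon$.*

*Proof.* Let $(\pi,\mathcal H,\xi)$ be the GNS representation of $\rho$. The algebras $M_L=\pi(D_L)''$ and $M_R=\pi(D_R)''$ commute and generate a factor, so they are factors. Both are hyperfinite.

The operator $H_\rho-\pi(W)$ is bounded below. It implements the dynamics with $W$ removed, which preserves $D_L$ and $D_R$. By (F3), the two restricted dynamics are implemented by positive operators $H_L,H_R$ affiliated with $M_L,M_R$.

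Now represent $\mathcal A=D_L\otimes D_R$ on $\mathcal H\otimes\mathcal H$, with one half on each tensor factor. Its weak closure is the factor $M=M_L\bar\otimes M_R$, and $\xi\otimes\xi$ induces the state $\sigma=\rho^{\mathrm{cut}}$. By (F1), $\tau$ is implemented here by
$$K=H_L\otimes1+1\otimes H_R+W.$$
This operator is bounded below and affiliated with $M$. Let $E_0=\inf\operatorname{spec}K$.

*Step 1: the bottom of the spectrum.* We claim that
$$E_0\le\rho(H_L)+\rho(H_R)+\rho(W),\tag{2}$$
where the first two terms are expectations in $\xi$, possibly infinite.

Define $K_b$ by replacing $H_L,H_R$ with $\min(H_L,b),\min(H_R,b)$ in the formula for $K$. Then $K_b\in M_L\otimes_{\min}M_R$. By (F4), $x\otimes y\mapsto\langle xy\xi,\xi\rangle$ is a state on this C\*-algebra. Hence $\inf\operatorname{spec}K_b$ is at most the right side of (2).

For $a>\|W\|$, functional calculus gives
$$\|(K_b-W+a)^{-1}-(K-W+a)^{-1}\|\le1/b.$$
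The Neumann series then shows that $(K_b+a)^{-1}\to(K+a)^{-1}$ in norm. So $\inf\operatorname{spec}K_b\to E_0$, which proves (2).

*Step 2: cooling.* We claim that
$$\inf_\Psi\Delta(\Psi\sigma,\sigma)\le E_0-\sigma(K)\in[-\infty,0],\tag{3}$$
where the infimum is over local channels.

Fix $E_0<a<b$, and put
$$p=1_{[E_0,a]}(K)\ne0,\qquad q=1_{(a,b]}(K),\qquad K'=K(p+q).$$
By comparison of projections in the factor $M$, there are partial isometries $v_j\in M$ with $\sum_jv_j^*v_j=q$ and $v_jv_j^*\le p$. Put
$$q_d=\sum_{j=1}^dv_j^*v_j,\qquad V=\sum_{j=1}^dv_j\otimes e_{j0},\qquad X=\frac\pi2(V+V^*).$$
For every vector $\zeta$,
$$e^{iX}(\zeta\otimes e_0)=(1-q_d)\zeta\otimes e_0+i\sum_{j=1}^dv_j\zeta\otimes e_j .$$
Since $X$ is supported under $p+q$, its time evolution is implemented by the bounded operator $K'$. Thus Lemma 3 applies to $X$, and
$$c(X)\le a\,\sigma(q_d)+\sigma\big((1-q_d)K'(1-q_d)-K'\big).$$
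As $d\to\infty$, the right side tends to $\sigma((a-K)q)$. As $b\to\infty$, this tends to $-\sigma((K-a)_+)\le a-\sigma(K)$. Apply Lemma 3 and let $a\downarrow E_0$ to obtain (3).

*Conclusion.* We have
$$\Delta(\Psi\sigma,\rho)=\Delta(\Psi\sigma,\sigma)+\sigma(W)-\rho(W).$$
If $\sigma(K)=\infty$, the lemma follows from (3). Otherwise $\sigma(K)=\rho(H_L)+\rho(H_R)+\sigma(W)$ with all terms finite, and the lemma follows from (2) and (3). ∎

For a ground state that is not factorial, we measure the centre before cutting. A *surgery* $\mathsf s$ consists of a local instrument $(\Phi_j)$ and local channels $(\Psi_j)$. Its output is
$$\mathsf s(\rho)=\sum_jp_j\,\Psi_j\big((\rho^j)^{\mathrm{cut}}\big),\qquad\text{where }\ \Phi_j\rho=p_j\rho^j .$$
Terms with $p_j=0$ are omitted. On any sufficiently large ball, the restriction of $\mathsf s(\rho)$ is a continuous function of the restriction of $\rho$.

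**Proposition 5.** *If $\rho$ is a ground state and $\varepsilon>0$, there is a surgery with $\Delta(\mathsf s(\rho),\rho)<\varepsilon$.*

*Proof.* Let $\rho=\int\sigma\,d\nu(\sigma)$ be the central decomposition. Almost every $\sigma$ is factorial. Each Borel set $Z$ of states corresponds to a central projection $z$ satisfying
$$\int_Z\sigma(a)\,d\nu=\langle az\xi,z\xi\rangle .$$
By (F2), $H_\rho z\xi=0$. So for local $a$,
$$\int_Z-i\sigma(a^*\delta a)\,d\nu=\langle H_\rho az\xi,az\xi\rangle\ge0 .$$
Testing on a countable dense subset of each local algebra shows that almost every $\sigma$ is a ground state.

For a local channel $\Psi$, the function $G_\Psi(\sigma)=\Delta(\Psi\sigma^{\mathrm{cut}},\sigma)$ is bounded and weak\* continuous. Fix $\kappa>0$. By Lemma 4, every factorial ground state has a closed convex neighbourhood on which some $G_\Psi$ is less than $\kappa$. Countably many of these neighbourhoods cover the factorial ground states.

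We can therefore partition the state space into Borel sets $Z_0,\dots,Z_d$ so that $\nu(Z_0)<\kappa$ and each $Z_j$ with $j\ge1$ lies in one such neighbourhood. Let $\Psi_j$ be the corresponding channel, and put $\Psi_0=\mathrm{id}$. By convexity, the barycentres $\sigma_j$ of the sets of positive measure satisfy
$$\sum_j\nu(Z_j)\,G_{\Psi_j}(\sigma_j)\le\kappa+2\|W\|\kappa .$$

Let $z_j$ be the central projection of $Z_j$. Choose self-adjoint matrices $X_j$ with $e^{iX_j}e_0=e_j$, and put $X=\sum_jz_j\otimes X_j$. Then $\delta X=0$, so $c(X)=0$. Also $e^{iX}(\xi\otimes e_0)=\sum_jz_j\xi\otimes e_j$.

Take $X'$ from Lemma 3, apply $e^{iX'}$, and measure in the basis $(e_j)$. This is a local instrument. We can make $\Delta(\sum_jp_j\rho^j,\rho)$ arbitrarily small and each $p_j\rho^j$ arbitrarily close to $\nu(Z_j)\sigma_j$. The proposition now follows from the identity
$$\Delta(\mathsf s(\rho),\rho)=\Delta\Big(\sum_jp_j\rho^j,\rho\Big)+\sum_jp_j\,G_{\Psi_j}(\rho^j).\qquad∎$$

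## 5. Theorem B for free groups

We may assume that $D$ is a full matrix algebra. Indeed, embed $D$ in one, extend the state by a conditional expectation at each site, and restrict the resulting models back to $D$.

Fix an invariant state $\omega$, and let $h$ be as in Section 4. A *system* consists of the following data, up to null sets.

- A measure-preserving right action of $\mathbb F$ on a standard probability space $(X,\mu)$. Its graph has an edge $(x,s)$ from $x$ to $xs$ for each $s\in\mathcal S$.
- A state $\rho_O$ on $D_O$ for each orbit $O$. We require that the expectation of any product of one-site operators placed at $xw_1,\dots,xw_j$ be measurable in $x$.
- A Borel set of *frozen* edges, all of whose connected components are finite.

The system has *girth $>\ell$* if $xw\ne x$ whenever $1\le|w|\le\ell$. In that case $w\mapsto xw$ pulls the orbit state back to a state $\rho_x$ on the ball of radius $\lfloor\ell/2\rfloor$. For $\ell\ge2k$, define the energy and the density of unfrozen edges by
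$$\mathcal E=\int\rho_x(h)\,d\mu(x),\qquad u=\sum_{s\in\mathcal S}\mu\{x:(x,s)\text{ is not frozen}\}.$$

Suppose that each orbit receives random marks, with a measurably varying law that depends only on the orbit. Then the space of pairs (point, marks on its orbit) again carries a measure-preserving action, with the same orbit graphs. We call this *adjoining marks*.

**Proposition 6.** *For every $\eta>0$, there are systems $\mathcal X_\ell$ of girth $>\ell$ such that*
$$u(\mathcal X_\ell)\to0,\qquad\limsup_\ell\mathcal E(\mathcal X_\ell)\le\omega(h)+\eta|\mathcal S|.$$

*Proof.* Choose $\mathcal X_\ell$ to minimize $\mathcal E+\eta u$ to within $1/\ell$ among systems of girth $>\ell$. One competitor is a free action with $\omega$ on every orbit and no frozen edges. This gives the bound on $\mathcal E$.

Suppose that $u(\mathcal X_\ell)\not\to0$. Along a subsequence, there are $s\in\mathcal S$ and $c>0$ such that
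$$U_\ell=\{x:(x,s)\text{ is not frozen}\}$$
has measure at least $c$. Let $\bar\rho_\ell$ be the average of $\rho_x$ over $U_\ell$. Along a further subsequence, $\bar\rho_\ell$ converges on local elements to a state $\bar\rho$ on $\mathcal A$. By Lemma 2 and Proposition 5, one of the following holds:

(a) there is a local channel $\Phi$ with $\Delta(\Phi\bar\rho,\bar\rho)<0$;

(b) there is a surgery at the edge $(1,s)$ with $\Delta(\mathsf s(\bar\rho),\bar\rho)<\eta/4$.

In each case, for large $\ell$, we will lower $\mathcal E+\eta u$ by an amount independent of $\ell$ while keeping girth $>\ell$. This contradicts the choice of $\mathcal X_\ell$.

*Step 1: windows.* Choose $m>2k$ so that all the operations involved are supported in $N_{m-2k}$. Only the terms $h_w$ with $w\in N_{m-k}$ contribute to $\Delta$, and these are supported in $N_m$.

Let $\ell\ge4m$, and adjoin independent uniform marks in $[0,1]$ to the vertices. The space $X$ is now nonatomic. Let $Y$ be the set of $x\in U_\ell$ whose mark is the largest in $xN_{2m}$. Then:

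- $\mu(Y)\ge c/|N_{2m}|$;
- the *windows* $xN_m$, $x\in Y$, are disjoint;
- the average of $\rho_x$ over $Y$ is $\bar\rho_\ell$.

In case (a), apply $\Phi$ in every window. By invariance of $\mu$, the energy changes by $\mu(Y)\big(\Delta(\Phi\bar\rho,\bar\rho)+o(1)\big)$, and $u$ is unchanged. This is the required contradiction. From now on assume (b).

*Step 2: measurement.* Apply the instrument of $\mathsf s$ in every window. On each orbit, this gives a joint law of the outcomes and, by disintegration, a conditional state given all outcomes. Adjoin the outcomes as marks and use these conditional states.

For $x\in Y$, let $j(x)$ be the outcome. Let $\rho_x^L$ and $\rho_x^R$ be the conditional states on the half-windows $x(N_m\cap L)$ and $x(N_m\cap R)$. Averaging over the outcomes in other windows does not affect the state in the window at $x$. So, writing $\Phi_j\bar\rho_\ell=p_j\bar\rho_\ell^{\,j}$, outcome $j$ has frequency $p_j$ in $Y$. The averages of $\rho_x^L$ and $\rho_x^R$ over $\{j(x)=j\}$ are the two half-window marginals of $\bar\rho_\ell^{\,j}$.

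*Step 3: matching.* Fix $\kappa>0$. Approximate $\rho_x^L$ and $\rho_x^R$ to within $\kappa$ in norm by states $a(x)$ and $b(x)$ that take finitely many values. Let $\nu$ be the law on triples $(j,a,b)$ under which $(j,a)$ and $(j,b)$ have their distributions on $Y$, and $a,b$ are conditionally independent given $j$.

By nonatomicity, there are maps $\alpha^+,\alpha^-$ on $Y$, both with law $\nu$, of the form
$$\alpha^+(x)=(j(x),a(x),\,\cdot\,),\qquad\alpha^-(x)=(j(x),\,\cdot\,,b(x)).$$
We claim that there are a measure-preserving bijection $\beta:Y\to Y$ and a Borel equivalence relation $\mathcal B$ with finite classes such that:

(i) $\alpha^-\circ\beta=\alpha^+$;

(ii) every frozen component lies in one $\mathcal B$-class;

(iii) $x$ and $(\beta x)s$ are $\mathcal B$-equivalent for all $x$ in a set $Y_0\subset Y$ of measure at least $\frac23\mu(Y)$.

To prove this, take a Borel transversal for the frozen components. Identify it, up to scaling of the measure, with $\{0,1\}^{\mathbb N}$ carrying fair coin tossing. Call two points $\mathcal B_r$-equivalent if the representatives of their components agree after the first $r$ coordinates. These relations are increasing, have finite classes, preserve $\mu$ and satisfy (ii). Their union is ergodic.

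Let $\mathbf e_t$ denote basis vectors indexed by triples. The function
$$f(x)=1_Y(x)\,\mathbf e_{\alpha^+(x)}-1_{Ys}(x)\,\mathbf e_{\alpha^-(xs^{-1})}$$
has integral zero. By backward martingale convergence, its averages over $\mathcal B_r$-classes tend to zero in $L^1$.

Within each class, match as many points $x\in Y$ as possible to distinct points $ys$ with $y\in Y$ and $\alpha^-(y)=\alpha^+(x)$, and set $\beta x=y$. This can be done in a Borel way, and it preserves measure. For large $r$, at least two thirds of $Y$ is matched. For each triple, the unmatched sets on the two sides have equal measure, so any measure-preserving bijections between them complete $\beta$. This proves the claim.

*Step 4: regluing.* Redirect each edge $(x,s)$, $x\in Y$, so that it ends at $(\beta x)s$. This defines a new measure-preserving action. No frozen edge has moved. Freeze the redirected edges with $x\in Y_0$. By (ii) and (iii), the frozen components remain finite, and $u$ falls by at least $\frac23\mu(Y)$.

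We restore the girth by a finite cover. A Borel graph of bounded degree has a finite Borel colouring [KST]. So we can colour $Y$ with finitely many colours such that distinct points within distance $\ell$ in the new graph have different colours.

By residual finiteness of free groups, there is a finite group $G$, with one generator for each colour, in which no nonempty reduced word of length at most $\ell$ is trivial. Pass to $X\times G$. Let the redirected edge at $x$ multiply the second coordinate on the right by the generator for the colour of $x$. Let all other edges preserve that coordinate. Frozen components lift to finite components, and $u$ is unchanged.

The cover has girth $>\ell$. To see this, consider a nonempty closed non-backtracking path of length at most $\ell$ in the reglued graph on $X$. It must use a redirected edge, because the old graph had girth $>\ell$. Its word in the generators of $G$ is reduced: a cancellation would mean crossing one edge and then crossing it back, with a short nonempty closed non-backtracking path of old edges in between. Hence the lifted path is not closed.

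*Step 5: repair.* Delete the redirected edges from the cover. Each remaining component is a copy of a subset of an old orbit. Give it the restriction of the conditional state from Step 2. On each new orbit, take the tensor product of these states.

The new window at $(x,\gamma)\in Y\times G$ consists of the old left half-window at $x$ and the old right half-window at $\beta x$. These halves have different $G$-coordinates, so they lie in different components. The window therefore has state $\rho_x^L\otimes\rho_{\beta x}^R$. The new windows are disjoint. Apply $\Psi_{j(x)}$ in each of them.

By (i), the triple $(j(x),a(x),b(\beta x))$ has law $\nu$. By Step 2, the average final window state is therefore within $4\kappa$ of the restriction of $\mathsf s(\bar\rho_\ell)$ to $N_m$.

Every energy term centred outside $(YN_{m-k})\times G$ avoids the cuts and the supports of the operations, so the total expectation of these terms is unchanged. All other terms lie inside windows. By invariance of the measure, the energy increases by at most
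$$\mu(Y)\big(\Delta(\mathsf s(\bar\rho),\bar\rho)+o(1)+4\kappa|N_m|\big).$$
For small $\kappa$ and large $\ell$, this is at most $\eta\mu(Y)/3$. Thus $\mathcal E+\eta u$ falls by at least
$$\frac{\eta\,\mu(Y)}3\ge\frac{\eta c}{3|N_{2m}|},$$
which is the required contradiction. ∎

*Proof of Theorem B for $\mathbb F$.* It suffices to treat $N=N_k$. Suppose that $\omega|_{D_N}\notin\mathcal K_N$. By separation, there are a self-adjoint $h\in D_N$ with $\|h\|\le1$ and a constant $c>0$ such that
$$\sigma(h)\ge\omega(h)+c\qquad\text{for all }\sigma\in\mathcal K_N.$$

Take the systems of Proposition 6, with $\eta|\mathcal S|<c$. Let $X^\circ$ be the set of $x$ for which all edges of the tree $xN_k$ are frozen. Then $\mu(X\setminus X^\circ)\le|N_k|\,u$.

Each frozen component $V$, with $V^\circ=V\cap X^\circ$ and the restricted state, is an $N$-model. Averaging the separating inequality over the components gives
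$$\omega(h)+c\le\int_{X^\circ}\rho_x(h)\,d\mu\le\mathcal E+|N_k|\,u .$$
Letting $\ell\to\infty$ contradicts Proposition 6. ∎

## 6. Theorem B in general

Fix an invariant state $\omega$ on $D_\Gamma$, a finite set $N\ni e$, and $\varepsilon>0$.

### Approximately treeable groups

Take an invariant random forest as in the definition. There are a finite symmetric set $\mathcal S\subset\Gamma$ and an integer $k$ with the following property. With probability greater than $1-\varepsilon$, every element of $N$ is joined to $e$ by a forest path of length at most $k$ with steps in $\mathcal S$.

Orient the edges using independent uniform vertex marks. Let $(X,\mu)$ be the resulting nonatomic space of marked forests. For $t\in\mathcal S$, let $X_t$ be the event that $(e,t)$ is an oriented edge. Extend the map $x\mapsto t^{-1}x$ on $X_t$ to a measure-preserving bijection of $X$. These bijections define a right action on $X$ of the free group $\mathbb F$ on the set $\mathcal S$. Write $w\mapsto\bar w$ for the natural homomorphism $\mathbb F\to\Gamma$.

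Given $x\in X$, call an edge $(w,wt)$ of the Cayley tree *real* if $xw\in X_t$. Reduced paths of real edges map to non-backtracking paths in a forest. So $w\mapsto\bar w$ is injective on every real component.

Pull $\omega$ back to each real component and take the product over the components. At each site, record the set of outgoing real edges as a classical label in $Z=2^{\mathcal S}$. Averaging over $x$ gives an $\mathbb F$-invariant state $\tilde\omega$ on $(D\otimes\mathbb C^Z)_{\mathbb F}$.

Call a label pattern on $N_{2k}$ *good* if it has positive probability and every $g\in N$ equals $\bar w_g$ for some $w_g\in N_k$ in the real component of $1$. The elements $w_g$ are unique. Good patterns have total probability greater than $1-\varepsilon$. Conditional on any good pattern, the state at the sites $(w_g)_{g\in N}$ is $\omega|_{D_N}$.

By Section 5, there is an $N_{2k}$-model $(V,V^\circ)$ whose statistic is within $\varepsilon'$ of the restriction of $\tilde\omega$. Its state is a mixture, over labellings $z\in Z^V$, of states $\rho_z$ on $D_V$. Let $V_z^\circ$ be the set of $v\in V^\circ$ such that $vN_{2k}\subset V^\circ$ and the pattern at $v$ is good. For such $v$, define $v\cdot g=vw_g$.

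This is an $N$-model. Injectivity in $g$ is clear. Suppose that $v\cdot g=v'\cdot g$, through words $w$ and $w'$. In the pattern at $v$, the word $ww'^{-1}$ lies in the real component of $1$ and has trivial image in $\Gamma$. So $w=w'$, and hence $v=v'$. Multiplicativity follows in the same way, by concatenating real paths.

The average over $z$ of the statistics of these models lies in $\mathcal K_N$. It is within $\varepsilon+(1+|N_{2k}|)\varepsilon'$ of $\omega|_{D_N}$. Letting $\varepsilon'\to0$ and then $\varepsilon\to0$ shows that $\omega$ is sofic.

### Co-amenable subgroups

Let $\Lambda\le\Gamma$ be co-amenable and approximately treeable. Choose a nonempty finite set $F$ of representatives of distinct cosets in $\Lambda\backslash\Gamma$ such that
$$F^\circ=\{f\in F:fN\subset\Lambda F\}$$
has at least $(1-\varepsilon)|F|$ elements. For $f\in F^\circ$ and $g\in N$, write uniquely $fg=\lambda(f,g)f'$, with $\lambda(f,g)\in\Lambda$ and $f'\in F$. Let $N'$ be the set of all the $\lambda(f,g)$.

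The restriction of $\omega$ to $\Lambda F$ is a $\Lambda$-invariant state with site algebra $D_F$. By the previous case, it has an $N'$-model $(V,V^\circ)$ with error less than $\varepsilon$. Keep its state on $D_{V\times F}$, take $V^\circ\times F^\circ$ as the distinguished subset, and define
$$(v,f)\,g=(v\lambda(f,g),\,f').$$
Uniqueness of the decomposition gives injectivity in each variable and multiplicativity. So this is an $N$-model, and its statistic is within $2\varepsilon$ of $\omega|_{D_N}$. This proves Theorem B, and with it Theorem A. ∎
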